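\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb R^n}
\newcommand{\sn}{\mathbb S^{n-1}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ninf}{O(n^{-\infty})}

\begin{document}

\title[The Sixth Busemann--Petty Problem]
{The Sixth Busemann--Petty Problem for Sections of Codimension Two and Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the product of the volume of a $k$-dimensional projection of an
origin-symmetric convex body in $\rn$ and the volume of the central section
orthogonal to it. For $k=1$ this is, up to a constant, the volume of the
inscribed cone from the sixth problem of Busemann and Petty. We prove that for
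$k=2,3$ and all sufficiently large $n$, ellipsoids are the only minimizers of
the largest such product among bodies of given volume. The argument also
applies to $k=1$. The tools include Radon transforms over mutually orthogonal
subspaces, estimates for the spherical harmonics of the cone measure, and a
construction of random $3$-planes adapted to the body.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an origin-symmetric convex body in $\rn$, and let $G_{n,k}$ be the
Grassmannian of $k$-dimensional linear subspaces. We write $P_\xi$ for the
orthogonal projection onto $\xi\in G_{n,k}$, $|\cdot|$ for the volume of the
appropriate dimension, and $\kappa_j$ for the volume of the unit ball in
$\mathbb R^j$. The subject of this article is the functional
\begin{equation}\label{Phi}
\Phi_k(K)=\frac{\kappa_n}{\kappa_k\,\kappa_{n-k}}\,
\max_{\xi\in G_{n,k}}\frac{|P_\xi K|\;|K\cap\xi^\perp|}{|K|}.
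\end{equation}
Since $P_\xi K$ can be identified with the image of $K$ in $\rn/\xi^\perp$,
this functional is $GL(n)$-invariant. It equals $1$ on ellipsoids. The question
is whether this value is the smallest one.

If $k=1$, then $|P_\xi K|\,|K\cap\xi^\perp|/(2n)$ is the largest volume of a
cone with base $K\cap\xi^\perp$ and apex in $K$. In this case the question
belongs to Problem 6 in the 1956 list of Busemann and Petty \cite{BP}. Related
minimax inequalities are due to Lutwak \cite{Lu}; see also Mustafaev
\cite{Mu}. Problem 5 of the same list asks whether these cones can all have the
same volume only for ellipsoids. It was solved near the ball by Alfonseca,
Nazarov, Ryabogin and Yaskin \cite{ANRY}, and a computer-assisted solution for
all $n\ge3$ was recently given by Shao \cite{Sh}.

For general $k$, the product in (\ref{Phi}) goes back to Rogers and Shephard
\cite{RS}, whose method gives $|P_\xi K|\,|K\cap\xi^\perp|\ge |K|$ for every
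$\xi$. For fixed $k$, this bounds $\Phi_k(K)$ from below by a quantity of order
$n^{-k/2}$. We know of no sharp lower bound in the literature for
$2\le k\le n-2$.

The cases $k=2,3$ contain a difficulty that is absent for $k=1$. To find a good
subspace one averages over $\xi$. If $k=1$, every weight on the sphere is
available for this purpose. If $k>1$, the weight must be the dual Radon
transform of a \emph{positive} measure on $G_{n,k}$. Lin, Liu and Xiong
\cite{LLX}, in their solution of the generalized Busemann--Petty problem,
showed that the $(n-3)$rd power of the radial function of $K$ is such a weight
for $k=3$. We need more than that, namely, control of the position of the
planes relative to the normals of $K$.

\vskip 0.2 truecm

{\bf Plan of the Paper and Main Results.} Our result is the following.

\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. If $n\ge n_0$
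and $k\in\{2,3\}$, then every origin-symmetric convex body $K\subset\rn$
satisfies
\[
\max_{\xi\in G_{n,k}}|P_\xi K|\;|K\cap\xi^\perp|\ \ge\
\frac{\kappa_k\,\kappa_{n-k}}{\kappa_n}\,|K|,
\]
with equality if and only if $K$ is an ellipsoid.
\end{theorem}

The proof is valid verbatim for $k=1$, and we assume $1\le k\le3$ throughout.
Section 2 collects known facts. In Section 3 we normalize $K$ and estimate its
$3$-dimensional projections. Section 4 deals with the spherical harmonics of
the cone measure. The random $3$-planes are constructed in Section 5. In
Section 6 we average over these planes and show that a body with
$\Phi_k(K)\le1$ is exponentially close to an ellipsoid. In Section 7 we show
that it is an ellipsoid. One technical proof is placed in the Appendix.

The constant $n_0$ is not computed. Small dimensions and the values $k\ge4$ are
not covered. In particular, we leave the following question unanswered.

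\vskip 0.2 truecm
\noindent{\bf Open Problem.} {\it Is Theorem \ref{main} true for all $n>k$?}

\section{Preliminaries}

\subsection{Notation}
Let $\sigma$ be the invariant probability measure on $\sn$. The norm and the
inner product of $L^2(\sigma)$ are denoted by $\|\cdot\|$ and $(\cdot,\cdot)$.
For a function $f$ on $\sn$, $\nabla f$ is its spherical gradient and $f_l$ is
its component in the space $\mathcal H_l$ of spherical harmonics of degree $l$.
Recall that $\sup Y^2\le\dim\mathcal H_l\,\|Y\|^2\le n^l\|Y\|^2$ for
$Y\in\mathcal H_l$. The closed $h$-neighborhood of a set $A$, in $\rn$ or in
$\sn$, is denoted by $A^h$.

The dimension $n$ is always sufficiently large, and all estimates are uniform
in $K$. Positive absolute constants are denoted by $c$ and $C$. We write
$a\lesssim b$ if $a\le C(\log n)^Cb$. When a degree $l$ or $L$ is said to be
fixed, the constants may depend on it. The symbol $\ninf$ means $O(n^{-m})$ for
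every $m$, and $o(\cdot)$ refers to $n\to\infty$.

\subsection{Radon Transforms over Mutually Orthogonal Subspaces}
For $\xi\in G_{n,j}$, let $(R_jf)(\xi)$ be the mean value of $f$ on
$\sn\cap\xi$. Let $M$ be the operator on even functions in $L^2(\sigma)$ that
acts on $\mathcal H_l$, $l$ even, as multiplication by
\begin{equation}\label{ml}
m_l=(-1)^{l/2}\,\frac{k(k+2)\cdots(k+l-2)}{(n-k)(n-k+2)\cdots(n-k+l-2)},
\qquad m_0=1.
\end{equation}
The sequence $|m_l|$ decreases, $m_4>0$, and $|m_l|\le Cn^{-l/2}$ for fixed
$l$. For every even polynomial $f$,
\begin{equation}\label{inter}
(R_{n-k}f)(\xi^\perp)=(R_kMf)(\xi),\qquad\xi\in G_{n,k};
\end{equation}
cf. \cite{Ko,Ru}. Indeed, if $P$ is a harmonic homogeneous polynomial of even
degree $l$, then $F(x)=P(x)e^{-|x|^2/2}$ has the Fourier transform
$\hat F=(2\pi)^{n/2}(-1)^{l/2}F$. It remains to write the equality
$\int_{\xi^\perp}F=(2\pi)^{-k}\int_\xi\hat F$ in polar coordinates.

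The operator $\mathcal F_r$ on $\sn$ with the kernel $\cos(r\,\theta\cdot u)$
has the multipliers
\[
j_l(r)=(-1)^{l/2}\,\Gamma(n/2)\,(2/r)^{n/2-1}J_{l+n/2-1}(r),
\qquad l\ \text{even}.
\]
The standard bounds $|J_\mu(r)|\le\min\{1,(r/2)^\mu/\Gamma(\mu+1)\}$ give
\begin{equation}\label{bessel}
|j_l(r)|\le(r/n)^l,\qquad |j_l(r)|\le n^{n/2}r^{1-n/2}.
\end{equation}
By Weber's integral \cite[\S13.24]{W},
\begin{equation}\label{weber}
m_l=c_n\int_0^\infty r^{k-1}j_l(r)\,dr,\qquad
c_n=\frac{2^{1-k}\,\Gamma((n-k)/2)}{\Gamma(n/2)\,\Gamma(k/2)}\le Cn^{-k/2}.
\end{equation}

\subsection{Isoperimetric Inequalities}
Let $X$ be a random vector in $\rn$ with an even log-concave density $f_X$ and
covariance matrix $s^2I$. By Klartag \cite[Theorems 1.1 and 1.2]{Kl}, the
Cheeger constant of $X$ is at least $c/(s\sqrt{\log n})$, and
\begin{equation}\label{poin}
\Var\varphi(X)\le Cs^2\log n\;\E|\nabla\varphi(X)|^2,\qquad
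f_X(0)\le(C\sqrt{\log n}/s)^n.
\end{equation}
For the passage from convex bodies to densities in the last bound, see Ball
\cite{Ba}. Integrating the Cheeger inequality, we get
\begin{equation}\label{cheeger}
\Prob(X\in A)\le e^{-ch/(s\sqrt{\log n})}\,\Prob(X\in A^h)
\quad\text{if}\quad\Prob(X\in A^h)\le1/2.
\end{equation}

Let $A\subset\sn$ and $a=\sigma(A)$. If $\Psi$ is the standard normal
distribution function, then $\sigma(A^h)\ge\Psi(\Psi^{-1}(a)+h\sqrt{n-2})$; see
\cite{BL}. The usual estimates of Gaussian tails yield
\begin{align}
\sigma(A^h\setminus A)&\ge ch\sqrt n\;a(1-a)\sqrt{\log(e/a)},
&&h\le n^{-1/2},\label{iso1}\\
1-\sigma(A^h)&\le(1-a)\exp\Big(-ch\sqrt{n\log\tfrac1{1-a}}\,\Big),
&&a\ge3/4.\label{iso2}
\end{align}
We also need the reverse H\"older inequality \cite{D}
\begin{equation}\label{hyper}
\|Y\|_{L^r(\sigma)}\le(r-1)^{l/2}\|Y\|,\qquad Y\in\mathcal H_l,\quad r\ge2.
\end{equation}

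\section{Setting of the Problem}

\subsection{Normalization}
From now on, $K$ is an origin-symmetric convex body such that
\begin{equation}\label{hyp}
\Phi_k(K)\le1.
\end{equation}
To prove Theorem \ref{main}, it suffices to show that $K$ is an ellipsoid.

Let $\rho$ be the radial function of $K$, and let $N=1/\rho$ be the restriction
of the norm $\|\cdot\|_K$ to $\sn$. Let $X$ be uniformly distributed in $K$.
The direction $\Theta=X/|X|$ is distributed according to the cone measure
\[
d\nu=p\,d\sigma,\qquad p=\alpha\rho^n,\qquad\alpha=\kappa_n/|K|.
\]
It is independent of $\|X\|_K=|X|N(\Theta)$, and $\Prob(\|X\|_K\le r)=r^n$ for
$0\le r\le1$. After a linear transformation we may assume that
\begin{center}
{\it $X$ has covariance matrix $s^2I$, and $1$ is a $\nu$-median of $\rho$.}
\end{center}
The first condition implies $(p\rho^2)_2=0$. We put
\[
g=N-1,\qquad H(x)=\min\{nx^2,|x|\},\qquad\delta_1=\int H(g)\,d\nu.
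\]
Note that $H(x+y)\le4H(x)+4H(y)$ and $\nu(|g|\ge1/n)\le n\delta_1$.

\begin{lemma}\label{basic}${}$\hfill

\noindent{\rm(i)} We have $s\sqrt n=1+O(n^{-1/3})$, $\;c\le N\le2\sqrt n$, and
$p\le(C\sqrt{\log n})^n$. The function $N$ is $2\sqrt n$-Lipschitz.

\noindent{\rm(ii)} Both $\Prob(\,||X|-1|>n^{-1/5})$ and
$\nu(|\rho-1|>2n^{-1/5})$ are at most
\[\ninf\,\delta_1+2\exp(-n^{4/5}/4).\]

\noindent{\rm(iii)} $\nu(\rho>1+n^{-1/3})\le\frac12\,\nu(\rho>1+n^{-1/3}/4)$.
\end{lemma}

\begin{proof}
(i) We have $\E|X|^2=ns^2$ and $\Var|X|\le Cs^2\log n$. Hence, with probability
$1-o(1)$, both $|X|$ and $\rho(\Theta)$ equal $s\sqrt n\,(1+O(n^{-1/3}))$. This
gives the first claim. The support function of $K$ is at least $s$, so that
$\|x\|_K\le|x|/s\le2\sqrt n\,|x|$.

By Brunn's theorem, $|K\cap\xi^\perp|/|K|$ is the maximum of the density of
$P_\xi X$. Since $\E|P_\xi X|^2=ks^2$, this maximum is at least $cs^{-k}$. As
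$\kappa_{n-k}/\kappa_n\le n^{k/2}$, (\ref{hyp}) gives $|P_\xi K|\le C$ for all
$\xi\in G_{n,k}$. Now take any $x_1\in K\setminus\{0\}$. For $2\le j\le k$, the
mean square distance from $X$ to the span of $x_1,\dots,x_{j-1}$ is at least
$(n-2)s^2$. So there is $x_j\in K$ at distance at least $1/2$ from this span.
If $\xi$ is spanned by $x_1,\dots,x_k$, then $|P_\xi K|\ge c|x_1|$. Thus
$\rho\le C$. The bound for $p=\kappa_n\rho^n/|K|$ follows from (\ref{poin}).

(ii) The probability that $||X|-1|\ge n^{-1/5}/2$ is $o(1)$. It also does not
exceed
\[
\nu(|g|\ge1/n)+\Prob(\|X\|_K\le1-n^{-1/5}/4)\le n\delta_1+\exp(-n^{4/5}/4).
\]
We apply (\ref{cheeger}) with $h=n^{-1/5}/2$. The estimate for $\rho$ follows
because, independently of $\Theta$, we have $\|X\|_K\ge1-1/n$ with probability
at least $1/2$.

(iii) For the same reason, the left-hand side is at most
$2\Prob(|X|>1+n^{-1/3}/2)$. We apply (\ref{cheeger}) with $h=n^{-1/3}/4$ and
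use $|X|\le\rho(\Theta)$.
\end{proof}

\subsection{Parallel Bodies of the Polar}
For $\tau>0$, let $D_\tau=(K^\circ)^\tau$ be the outer parallel body of the
polar of $K$. Its support function is $N+\tau$. We write its radial function as
$N_\tau+\tau$, so that $0<N_\tau\le N$.

The distance to $K^\circ$ is a $C^1$ function outside $K^\circ$. Its gradient
on $\partial D_\tau$ is the outer unit normal $\mathbf n$, which is
$(1/\tau)$-Lipschitz there. Let $\beta_\tau(u)$ be the angle between $u$ and
the normal at the point $y=(N_\tau(u)+\tau)u$. Since
$y\cdot\mathbf n\ge\tau$, the implicit function theorem shows that $N_\tau(u)$
is a $C^1$ function of $(\tau,u)$, and
\begin{equation}\label{par}
\begin{gathered}
\cos\beta_\tau\ge\frac{\tau}{N_\tau+\tau},\qquad
\partial_\tau N_\tau=\sec\beta_\tau-1,\\
|\nabla N_\tau|=(N_\tau+\tau)\tan\beta_\tau.
\end{gathered}
\end{equation}
Since $y-\tau\mathbf n\in K^\circ$, we also have
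$N-N_\tau\ge\tau(1-\cos\beta_\tau)$. We set
\[
N_*=N_{1/9},\qquad Q=N-N_*,\qquad\delta_2=\int Q\,d\nu,\qquad
\delta=\delta_1+\delta_2.
\]
By Lemma \ref{basic}, $\delta\le C$. If $\delta=0$, then $K$ is the unit ball.

In what follows, $1/9\le\tau\le9$. The above formulas give
\begin{equation}\label{Q}
\begin{gathered}
0\le N-N_\tau\le Q,\qquad 1-\cos\beta_\tau\le9Q,\\
\int_{1/9}^9(\sec\beta_\tau-1)\,d\tau\le Q,
\end{gathered}
\end{equation}
and, at the points where $N_\tau\le2$,
\begin{equation}\label{grad}
|\nabla N_\tau|^2\le C\min\{1,\ \sec\beta_\tau-1,\ Q\}.
\end{equation}

\begin{lemma}\label{local}
Let $0<d\le n^{-1/6}$, $|g(u_0)|\le d^2$, and $Q(u_0)\le d^2$. Then
$|N_\tau-1|\le Cd^2$ and $|\nabla N_\tau|\le Cd$ within distance $d$ of $u_0$.
\end{lemma}

\begin{proof}
By (\ref{Q}), $|N_\tau(u_0)-1|\le2d^2$ and $\beta_\tau(u_0)\le Cd$. Move from
$u_0$ along a geodesic with unit speed. As long as $N_\tau\le2$, the point $y$
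has bounded speed by (\ref{grad}), so that $\beta_\tau$ is $C$-Lipschitz. Up to
time $d$ we then have $\beta_\tau\le Cd$, hence $|\nabla N_\tau|\le Cd$ and
$|N_\tau-1|\le Cd^2$. In particular, the value $2$ is not reached.
\end{proof}

\subsection{An Inequality on Three-Dimensional Subspaces}
Put $q=pN^k$. By integration in polar coordinates, (\ref{hyp}) reads
\begin{equation}\label{hyp2}
(R_{n-k}q)(\xi^\perp)\le\kappa_k/|P_\xi K|,\qquad\xi\in G_{n,k}.
\end{equation}
For $\eta\in G_{n,3}$, let $\Omega(\eta)$ be the mean value of the left-hand
side over all $k$-dimensional $\xi\subset\eta$.

\begin{lemma}\label{three}
We have $\Omega\le8n^{3/2}$. If $N_*\le2$ on $\sn\cap\eta$, then
\begin{equation}\label{key}
\Omega(\eta)\le R_3\big(N_*^k+C|P_\eta\nabla N_*|^2\big)(\eta).
\end{equation}
\end{lemma}

\begin{proof}
We denote mean values over $\sn\cap\eta$ by $\langle\cdot\rangle$. Let
$N^\eta\le N$ be the norm on $\eta$ with the unit ball $P_\eta K$. For
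$\xi\subset\eta$ we have $P_\xi K\supset\xi\cap P_\eta K$. Hence, by Jensen's
inequality, $\kappa_k/|P_\xi K|\le R_k((N^\eta)^k)(\xi)$. Thus
$\Omega(\eta)\le\langle(N^\eta)^k\rangle\le8n^{3/2}$.

Let $h$ and $r=N_*+1/9$ be the support function and the radial function of the
$3$-dimensional body $D=D_{1/9}\cap\eta$. Since $N^\eta$ is the support
function of $K^\circ\cap\eta$, we have $N^\eta\le h-1/9$. If $N_*\le2$ on
$\sn\cap\eta$, then $1/9\le r\le h\le3$, and so
\[
\langle(N^\eta)^k\rangle\le\langle N_*^k\rangle+C\langle h-r\rangle.
\]
Put $\varepsilon=\langle|P_\eta\nabla N_*|^2\rangle$. By (\ref{grad}),
$\varepsilon\le C$. The surface area of $D$, divided by $4\pi$, equals
\[
S=\big\langle r\sqrt{r^2+|P_\eta\nabla N_*|^2}\,\big\rangle
\le\langle r^2\rangle+\varepsilon/2.
\]
Minkowski's quadratic inequality for the volume, surface area and mean width
\cite[Section 7.2]{Sch} states that
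$\langle h\rangle\langle r^3\rangle\le S^2$. Since
$\langle r^2\rangle^2\le\langle r\rangle\langle r^3\rangle$, we obtain
\[
\langle h\rangle\le\langle r\rangle
\Big(1+\frac{\varepsilon}{2\langle r^2\rangle}\Big)^2
\le\langle r\rangle+C\varepsilon.\qedhere
\]
\end{proof}

\section{Spherical Harmonics of the Cone Measure}

The first lemma is proved by iterating the construction of Stein kernels from
the Poincar\'e inequality; cf. \cite{CFP,F}. We set
$B_l=(\log n)^{7l}\,n^{\lfloor l/4\rfloor}$.

\begin{lemma}\label{moment}
If $l\le(\log n)^5$ and $Y\in\mathcal H_l$, then
$\int Y^2d\nu\le B_l\|Y\|^2$. Consequently,
\begin{equation}\label{comp}
\|(p\varphi)_l\|^2\le B_l\int\varphi^2d\nu,\qquad\varphi\in L^2(\nu).
\end{equation}
\end{lemma}

\begin{proof}
In this proof the expectations refer to $X/s$. Its Poincar\'e constant $b$
satisfies $1\le b\le C\log n$. Let $A_l$ be the supremum of
$\E P^2/\|P\|_\gamma^2$ over harmonic homogeneous polynomials $P$ of degree
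$l$, where $\|\cdot\|_\gamma$ is the $L^2$ norm for the standard Gaussian
measure. Since $\sum_i\|\partial_iP\|_\gamma^2=l\|P\|_\gamma^2$, we have
$\Var P\le b\,lA_{l-1}\|P\|_\gamma^2$. Moreover, $\E P=0$ for $l=1,2,3$.

If $\E f=0$, the Riesz representation theorem gives a vector field $Tf$ such
that $\E|Tf|^2\le b\,\E f^2$ and $\E f\psi=\E\,Tf\cdot\nabla\psi$ for all
polynomials $\psi$. If $f$ is even or odd, we can take $Tf$ of the opposite
parity. The functions $t_{ij}=(Tx_i)_j$ are even, with mean values
$\delta_{ij}$. The functions $t_{ijm}=(T(t_{ij}-\delta_{ij}))_m$ are odd, so
that $t_{ijmr}=(Tt_{ijm})_r$ are defined, and
$\sum\E\,t_{ijmr}^2\le b^3n$. By Euler's identity and harmonicity,
\[
l\,\E P=\sum\E\,(t_{ij}-\delta_{ij})\,\partial_i\partial_jP
=\sum\E\,t_{ijmr}\,\partial_i\partial_j\partial_m\partial_rP.
\]
Hence $A_l\le b\,lA_{l-1}+b^3l^2nA_{l-4}$, the last term being absent for
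$l<4$. By induction, $A_l\le(2bl)^ln^{\lfloor l/4\rfloor}$.

Now let $l\ge1$, $\|Y\|=1$, and $P(x)=|x|^lY(x/|x|)$. Then
$\|P\|_\gamma^2\le(2n)^l$, and by (\ref{cheeger})
\[
\int Y^2d\nu\le8^lA_l+n^l\,\Prob(|X/s|<\sqrt n/2)\le8^lA_l+1\le B_l.
\]
The estimate (\ref{comp}) follows by duality.
\end{proof}

The next lemma allows us to discard harmonics of high degree. It is proved in
the Appendix.

\begin{lemma}\label{tail}
Let $L\ge2$ be a fixed even integer. If $V=p\varphi$, where $\varphi$ is even
and continuous and $\int\varphi^2d\nu\le C$, then
\[
\Big|\sum_{l\ge L}m_l\,(V_l,q_l)\Big|\lesssim n^{-L/5}.
\]
\end{lemma}

Finally, we compare $\nu$ with the uniform measure on a subset of the sphere.

\begin{lemma}\label{set}
Let $n\delta_1\le1/2$, $A=\{g\le1/n\}$, and $a=\sigma(A)$. Then
\[
1/8\le\alpha a\le e,\qquad(1-a)\sqrt{\log(e/a)}\le Cn^2\delta_1,
\]
and $p=\alpha\one_A+p\varphi$ with $\int\varphi^2d\nu\le Cn\delta_1$. In
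particular, $|\alpha a-1|\le C\sqrt{n\delta_1}$.
\end{lemma}

\begin{proof}
Recall that $p=\alpha(1+g)^{-n}$. We have $p\ge\alpha/e$ on $A$. We have
$p\le4\alpha$ on the set $\{|g|\le1/n\}\subset A$, whose $\nu$-measure is at
least $1/2$. This proves the first claim.

For $h=n^{-3/2}/2$, we have $1/n<g\le2/n$ on $A^h\setminus A$. Hence
$\sigma(A^h\setminus A)\le e^2n\delta_1/\alpha\le Cn\delta_1a$, and the second
claim follows from (\ref{iso1}).

The function $\varphi$ equals $1-(1+g)^n$ on $A$ and $1$ elsewhere. Therefore
$\varphi^2\le C\min\{1,n^2g^2\}\le CnH(g)$.
\end{proof}

\section{Random Three-Dimensional Planes}

\subsection{A Random Matrix with Prescribed Columns}

\begin{lemma}\label{matrix}
For every $\lambda>0$ there is a random $n\times3$ matrix $Z=(Z_1,Z_2,Z_3)$
with the following properties.

\noindent{\rm(i)} $ZO$ has the same law as $Z$ for every $O\in O(3)$.

\noindent{\rm(ii)} The density of $Z_1$ is proportional to
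$\one_K(x)\,e^{-\lambda|x|^2/2}$.

\noindent{\rm(iii)} Almost surely, $\E(Z_jZ_j^T\mid Z_1)\le\lambda^{-1}I$ for
$j=2,3$.
\end{lemma}

\begin{proof}
Let $y_1,y_2,\dots$ be dense in $\partial K^\circ$. Fix $m$ and choose
$\chi\in C_c^\infty(\mathbb R)$ which is non-increasing on $[0,\infty)$, equals
$1$ on $[0,1]$, and vanishes on $[1+1/m,\infty)$. For a positive semi-definite
matrix $\Lambda$, the Cauchy--Binet formula gives
\[
\det\Big(\Lambda+\sum_{j=1}^mt_j\,y_jy_j^T\Big)
=\sum_{J\subset\{1,\dots,m\}}c_J(\Lambda)\prod_{j\in J}t_j,
\qquad c_J(\Lambda)\ge0.
\]
On matrices $z=(z_1,z_2,z_3)$, with the Hilbert--Schmidt norm $|z|$, we define
\[
F_\Lambda(z)=e^{-\lambda|z|^2/2}\sum_Jc_J(\Lambda)
\prod_{j\in J}\big(-2\chi'(|z^Ty_j|^2)\big)\prod_{j\notin J}\chi(|z^Ty_j|^2).
\]
This function is non-negative and right $O(3)$-invariant. Write
$\chi(r)=\int e^{-itr/2}\tilde\chi(t)\,dt$ with a Schwartz function
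$\tilde\chi$, and set $A_t=\lambda I+i\sum_jt_jy_jy_j^T$. Then
\[
F_\Lambda(z)=\int_{\mathbb R^m}\det(A_t-\lambda I+\Lambda)\,
e^{-\operatorname{tr}(z^TA_tz)/2}\prod_j\tilde\chi(t_j)\,dt.
\]
We integrate in $(z_2,z_3)$. The real part of $A_t$ is $\lambda I$, so that
Fubini's theorem applies. The Gaussian integral in these two variables equals
$(2\pi)^n/\det A_t$. An additional factor $(z_2\cdot v)^2$ multiplies it by
$v^TA_t^{-1}v$. Consequently,
\begin{equation}\label{marg}
\int F_{\lambda I}\,dz_2\,dz_3
=(2\pi)^ne^{-\lambda|z_1|^2/2}\prod_{j=1}^m\chi((z_1\cdot y_j)^2).
\end{equation}
Since $\det(A_t-\lambda vv^T)=(1-\lambda v^TA_t^{-1}v)\det A_t$, we also have,
for every unit vector $v$,
\begin{equation}\label{cond}
\int\big(1-\lambda(z_2\cdot v)^2\big)F_{\lambda I}\,dz_2\,dz_3
=\int F_{\lambda(I-vv^T)}\,dz_2\,dz_3\ge0.
\end{equation}

Normalize $F_{\lambda I}$ to a probability density and let $m\to\infty$. By
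(\ref{marg}), the law of each column converges to the law in (ii). Hence a
subsequence converges weakly, and the limit satisfies (i) and (ii). By
(\ref{cond}) and lower semicontinuity,
$\E\,\psi(Z_1)(Z_2\cdot v)^2\le\lambda^{-1}\E\,\psi(Z_1)$ for all bounded
continuous $\psi\ge0$. Together with (i), this gives (iii).
\end{proof}

\subsection{The Induced Measure on the Grassmannian}
Let $\widetilde\Prob$ be the probability measure whose density with respect to
the law of $Z$ is proportional to $|Z_1|^{-3}$. Since
$\E\int_{\mathbb S^2}|Zv|^{-3}dv<\infty$, the range $\eta$ of $Z$ is almost
surely $3$-dimensional. Put $\theta=Z_1/|Z_1|$. The map $v\mapsto Zv/|Zv|$ from
$\mathbb S^2$ to $\sn\cap\eta$ has the Jacobian $\det(Z^TZ)^{1/2}|Zv|^{-3}$.
Hence, by (i),
\begin{equation}\label{unif}
\text{under $\widetilde\Prob$, given $ZZ^T$, the point $\theta$ is uniform on
$\sn\cap\eta$.}
\end{equation}
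Property (iii) remains valid under $\widetilde\Prob$. By (ii), the density of
$\theta$ under $\widetilde\Prob$, with respect to $\sigma$, is
\begin{equation}\label{W}
W=\frac{p\,w}{\int w\,d\nu},\qquad
w=N^3\,(n-3)\int_0^1e^{-\lambda\rho^2r^2/2}\,r^{n-4}\,dr.
\end{equation}
We obtain the duality relation
\begin{equation}\label{dual}
\widetilde\E\,\Omega(\eta)=(W,Mq).
\end{equation}
Indeed, if $q$ is replaced by an even polynomial, then $\Omega=R_3Mq$ by
(\ref{inter}), and (\ref{dual}) follows from (\ref{unif}). Both sides are
continuous in $q$ for the uniform norm.

\begin{remark}
Formula (\ref{unif}) says that $W$ is the dual Radon transform of a positive
measure on $G_{n,3}$. This part of the conclusion also follows from the theorem
of Lin, Liu and Xiong \cite{LLX}, which rests on a different determinant. Their
theorem has no analogue for planes of dimension $4$ or more \cite{BZ}. What we
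need in addition is (iii). The use of non-negative minors in Lemma \ref{matrix}
is similar to that in Royen's proof of the Gaussian correlation inequality
\cite{Ro}. The cancellation of two dimensions by a determinant is the mechanism
of dimensional reduction; cf. \cite{BI}.
\end{remark}

\section{Reduction to Nearly Spherical Bodies}

\begin{theorem}\label{close}
If $n$ is sufficiently large, then $\delta<\exp(-n^{3/4})$.
\end{theorem}

\begin{proof}
Suppose that $\delta\ge\exp(-n^{3/4})$. Then the quantities in Lemma
\ref{basic}(ii) are $\ninf\delta$. Thus $|g|\le3n^{-1/5}$ outside a set of
$\nu$-measure $\ninf\delta$. Since $g^2\le\max\{1/n,|g|\}H(g)$, it follows that
\begin{equation}\label{g2}
\int g^2d\nu\le Cn^{-1/5}\delta.
\end{equation}

\vskip 0.2 truecm
\noindent STEP 1. We claim that
\begin{equation}\label{d2}
\delta\lesssim\delta_2.
\end{equation}
This is an infimum convolution inequality in the spirit of \cite{BGL}. By
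(\ref{Q}), there is $\tau$ with $\int(\sec\beta_\tau-1)\,d\nu\le\delta_2$. Let
$\psi=\min\{N_\tau,2\}$ and $\bar\psi=\int\psi\,d\nu$. We apply (\ref{poin}) to
the function $\psi(x/|x|)\in W^{1,2}(K)$. By (\ref{grad}),
\[
n\int(\psi-\bar\psi)^2d\nu\lesssim\int N^2|\nabla\psi|^2d\nu
\le C\delta_2+\ninf\delta.
\]
Since $0\le N-\psi\le Q+(N-2)_+$, we get
$\int H(N-\bar\psi)\,d\nu\lesssim\delta_2+\ninf\delta$. Because $1$ is a median
of $N$, we also have $H(1-\bar\psi)\le2\int H(N-\bar\psi)\,d\nu$. Hence
$\delta_1\lesssim\delta_2+\ninf\delta$, which gives (\ref{d2}).

\vskip 0.2 truecm
\noindent STEP 2. We average (\ref{key}) over the planes from Section 5. The
parameter $\lambda$ will be an absolute constant. Let $\mathcal G$ be the event
that $|Zv|\ge1/2$ for all $v\in\mathbb S^2$. It depends only on $ZZ^T$.

Almost surely $Z(\mathbb S^2)\subset K$, so that $Z$ has bounded norm. Hence
$\mathcal G$ holds if $|Zv|\ge3/4$ for all $v$ in a fixed finite net. The
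density of each $Zv$ is at most a constant multiple of that of $X$. By Lemma
\ref{basic}(ii), $\Prob(\mathcal G^c)=\ninf\delta$. Further,
$|Z_1|^{-3}\le Cn^{3/2}$ unless $\|Z_1\|_K<1/2$, and the latter event has
$\widetilde\Prob$-probability $O(2^{-n})$. Thus
$\widetilde\Prob(\mathcal G^c)=\ninf\delta$.

On $\mathcal G$ we have $N_*\le N\le2$ on $\sn\cap\eta$, and
$|P_\eta y|\le2|Z^Ty|$ for all $y\in\rn$. The vector $\nabla N_*(\theta)$ is a
function of $Z_1$ and is orthogonal to $Z_1$. By Lemma \ref{matrix}(iii) and
(\ref{grad}),
\[
\widetilde\E\,\one_{\mathcal G}\,|P_\eta\nabla N_*(\theta)|^2
\le\frac8\lambda\int_{N\le2}|\nabla N_*|^2\,W d\sigma
\le\frac C\lambda\int QW\,d\sigma.
\]
Also $N_*^k\le N^{k-1}N_*\le N^k-cQ$. Hence Lemma \ref{three}, (\ref{unif}) and
(\ref{dual}) give
\[
(W,Mq)\le\int N^kW\,d\sigma-\Big(c-\frac C\lambda\Big)\int QW\,d\sigma
+\ninf\delta,
\]
where $c$ and $C$ do not depend on $\lambda$. We fix $\lambda=2C/c$. By
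(\ref{W}) and Lemma \ref{basic}, $W\ge cp$. Therefore
\begin{equation}\label{avg}
c\,\delta_2\le\int(N^kW-q)\,d\sigma-\sum_{l\ge2}m_l\,(W_l,q_l)+\ninf\delta.
\end{equation}

Write $W=p(1+w_1)$, $q=p(1+w_2)$, and $\rho^2=1+w_3$. As functions of $N$, the
quantities $w$, $N^k$, $\rho^2$ are $C$-Lipschitz for $c\le N\le2$, and they
are everywhere at most $Cn^{3/2}$. By (\ref{g2}),
\begin{equation}\label{wj}
\int w_j^2\,d\nu\le Cn^{-1/5}\delta,\qquad j=1,2,3.
\end{equation}
Since $\int w_1d\nu=0$, the integral in (\ref{avg}) equals
$\int w_1w_2\,d\nu=O(n^{-1/5})\delta$. Since $(p\rho^2)_2=0$, we have
$W_2=(p(w_1-w_3))_2$ and $q_2=(p(w_2-w_3))_2$. By (\ref{comp}), it follows that
$|m_2(W_2,q_2)|\lesssim\delta/n$. In degree $4$ we use the sign of $m_4$:
\[
-m_4\,(W_4,q_4)\le\frac{m_4}4\,\|W_4-q_4\|^2\lesssim n^{-2}B_4\,\delta
\lesssim\delta/n.
\]
By (\ref{d2}), all these terms can be absorbed in the left-hand side of
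(\ref{avg}). Thus
\begin{equation}\label{S}
\delta\lesssim|\Sigma|,\qquad\Sigma=\sum_{l\ge6}m_l\,(W_l,q_l).
\end{equation}

\vskip 0.2 truecm
\noindent STEP 3. Let us show that $\delta=\ninf$. For fixed even $l\ge6$ we
have $n^{-l/2}B_l\lesssim n^{-2}$. Hence, for fixed even $L$, the relations
(\ref{S}), (\ref{comp}), (\ref{wj}) and Lemma \ref{tail} yield
\begin{equation}\label{star}
\delta\lesssim\sum_{6\le l<L}n^{-l/2}\|p_l\|^2+n^{-L/5}.
\end{equation}
Taking $L=10$ and using $\|p_l\|^2\le B_l$, we first get
$\delta\lesssim n^{-2}$. So Lemma \ref{set} applies, and it shows that
$\log(e/a)\lesssim1$.

We now use hypercontractivity in the manner of Klartag and Regev \cite{KR}. For
fixed $l\ge1$, H\"older's inequality and (\ref{hyper}) with $r=2+\log(1/a)$
give $\|(\one_A/a)_l\|^2\le e^2\log^l(e/a)\lesssim1$. By Parseval's equality,
the same quantity is at most $(1-a)/a$. We use the first bound if $a\le1/2$ and
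the second one otherwise. In both cases
\[
\|(\one_A/a)_l\|^2\lesssim1-a\le Cn^2\delta.
\]
By Lemma \ref{set} and (\ref{comp}), for fixed even $l\ge6$ we obtain
\[
n^{-l/2}\|p_l\|^2\lesssim n^{-3}\cdot n^2\delta+n^{-2}\cdot n\delta
\lesssim\delta/n.
\]
Now (\ref{star}) gives $\delta\lesssim n^{-L/5}$ for every fixed $L$, as
claimed. In particular, $a$ and $\alpha$ are $1+o(1)$.

\vskip 0.2 truecm
\noindent STEP 4. It remains to estimate $\Sigma$ without an additive error.
Let $M^\sharp$ be obtained from $M$ by replacing $m_0,m_2,m_4$ with zero, so
that $\Sigma=(W-\alpha,M^\sharp(q-\alpha))$. By (\ref{weber}),
$M=c_n\int_0^\infty r^{k-1}\mathcal F_r\,dr$. We split this integral at
$r=n^4$ and use the second bound in (\ref{bessel}). This gives
$M^\sharp=M'+M''$, where the kernel of $M'$ is bounded by $Cn^{12}$ and the
$L^2$ operator norm of $M''$ is at most $n^{-n}$.

Let $U=\{g<-1/n\}$. Write $W-\alpha=W'+W''$ and $q-\alpha=q'+q''$, where
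$W''=W\one_U$ and $q''=q\one_U$. Outside $U$ we have $p\le C$, and
$\sigma(U)\le C\nu(U)\le Cn\delta$. Hence, by Lemma \ref{set} and (\ref{wj}),
\[
\|W'\|^2+\|q'\|^2\le Cn^2\delta.
\]
On $U$ we have $W+q\le Cp$. By Lemma \ref{basic}(i),
\[
\int(W''+q'')\,d\sigma\le Cn\delta,\qquad
\|W''\|^2+\|q''\|^2\le(C\log n)^n\delta.
\]
Thus $|(W',M^\sharp q')|\le C|m_6|\,n^2\delta\le C\delta/n$. Each of the three
other pairings is at most
\[
Cn^{14}\delta^{3/2}+n^{-n}(C\log n)^n\delta=\ninf\delta.
\]
So $|\Sigma|\le C\delta/n$, which contradicts (\ref{S}).
\end{proof}

\section{Nearly Spherical Bodies}

Once $\delta$ is as small as in Theorem \ref{close}, it is enough to average
(\ref{key}) with respect to the invariant measure on $G_{n,3}$. As in
\cite{ANRY}, the harmonics of degree $2$ are removed by the choice of position.
Note that $K$ need not be close to the ball in the Hausdorff metric, so that
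some exceptional directions must be treated first.

\vskip 0.2 truecm
\noindent{\it Proof of Theorem \ref{main}.} We have to show that $\delta=0$.
Suppose that $0<\delta<\exp(-n^{3/4})$, and put
\[
x=n^{-17/10},\qquad\Delta=\delta_2+n^{-10}\delta,\qquad
f^\tau=\min\{N_\tau,2\}-1,\qquad f=f^{1/9}.
\]
We call a quantity \emph{negligible} if it is $\ninf\delta$. An example is
$n^C\delta^{3/2}$. A negligible quantity multiplied by a fixed power of $n$ is
$o(\Delta)$. By Lemma \ref{set}, $\alpha=1+o(1)$ and
$\sigma(g>1/n)\le Cn^2\delta$.

\vskip 0.2 truecm
\noindent STEP 1. Let $O$ be the set where $|g|>x$ or $Q>x$. By Markov's
inequality, $\nu(O)\le n^3\delta$. Since $p\ge c$ on $\{g\le1/n\}$, also
$\sigma(O)\le Cn^3\delta$. Let $d(u)$ be the distance from $u$ to the
complement of $O$, and let
\[
S_0=\{u:\ d(u)>\sqrt x\}.
\]
By Lemma \ref{local},
\begin{equation}\label{off}
|f^\tau|\le Cx,\qquad|\nabla f^\tau|^2\le Cx,\qquad g=f+Q\ge-Cx
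\qquad\text{outside }S_0.
\end{equation}

We claim that $\sigma(S_0)$ and $\nu(S_0)$ are negligible. By (\ref{iso2}),
\begin{equation}\label{dist}
\sigma(d>h)\le\exp(-cn^{7/8}h)\,\sigma(O),\qquad h>0.
\end{equation}
Since $n^{7/8}\sqrt x=n^{1/40}$, this proves the claim for $\sigma$. Next, on
the part of $S_0$ where $\rho\le1+n^{-1/3}$ we have
\[
p\le2\exp(Cn^{5/6}d).
\]
Indeed, if $d\le n^{-1/6}$, then $N\ge N_*\ge1-Cd^2$ by Lemma \ref{local}. If
$d>n^{-1/6}$, we use $p\le2\exp(n^{2/3})$. Since $5/6<7/8$, (\ref{dist}) shows
that the $\nu$-measure of this part is negligible. By (\ref{off}), $S_0$
contains $\{\rho>1+n^{-1/3}/4\}$. So, by Lemma \ref{basic}(iii), the remaining
part has $\nu$-measure at most $\nu(S_0)/2$. The claim follows.

\vskip 0.2 truecm
\noindent STEP 2. We split the complement of $S_0$ into the set $S_1$ where
$g\le n^{-3/2}$ and the set $S_2$ where $g>n^{-3/2}$. On $S_1$ we have
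$p=1+o(1)$ and $Q\le2n^{-3/2}$. On $S_2$ we have $p\le2$ and $Q\ge g/2$. Hence
\[
\sigma(S_2\cap\{g\le1/n\})\le Cn^{3/2}\delta_2,\qquad
\sigma(1/n<g\le2/n)\le Cn\Delta.
\]
By (\ref{iso2}) with $A=\{g\le1/n\}$ and $h=n^{-3/2}/2$, the last measure is at
least $cn^{-5/8}\sigma(g>1/n)$. Therefore
\begin{equation}\label{S2}
\sigma(S_2)\le Cn^{13/8}\Delta,\qquad x\,\sigma(S_2)=o(\Delta).
\end{equation}

\vskip 0.2 truecm
\noindent STEP 3. Let us prove that
\begin{equation}\label{gap}
n\|f-f_0\|^2\le(5/8+o(1))\Delta,\qquad n\|f\|^2\le C\Delta.
\end{equation}
By (\ref{Q}), $\beta_\tau=o(1)$ on $S_1$. We use (\ref{par}) on $S_1$,
(\ref{off}) and (\ref{S2}) on $S_2$, and (\ref{grad}) on $S_0$. Uniformly in
$\tau$, this gives
\begin{align*}
\|\nabla f^\tau\|^2&\le(2+o(1))(1+\tau)^2\int(\sec\beta_\tau-1)\,d\nu
+o(\Delta),\\
\|f^\tau-f\|^2&\le Cx\delta_2+Cx^2\sigma(S_2)+4\sigma(S_0)=o(\Delta/n).
\end{align*}
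Let $f^\sharp=\sum_{l\ge4}f_l$. On $\mathcal H_l$ with $l\ge4$, the eigenvalues
of the spherical Laplacian exceed $4n$ in absolute value. Hence
$\|\nabla f^\tau\|\ge2\sqrt n\,\|f^\sharp\|-o(\sqrt\Delta)$. We divide the
first estimate by $2(1+\tau)^2$ and integrate in $\tau$. Using (\ref{Q}) and
$\int_{1/9}^9(1+\tau)^{-2}d\tau=4/5$, we obtain
\begin{equation}\label{sharp}
n\|f^\sharp\|^2\le(5/8+o(1))\Delta.
\end{equation}

Since $f$ is even, it remains to estimate $f_2$ and $f_0$. On $S_1$ we have
$\alpha-p=(1+o(1))\,n(f+Q)$. Therefore, on the whole sphere,
\begin{equation}\label{lin}
\alpha-p=nf+r'+r'',\qquad|r''|\le o(n)\,|f|.
\end{equation}
Here $|r'|\le2nQ$ on $S_1$, $|r'|\le C$ on $S_2$, and $|r'|\le p+2n$ on $S_0$.
Since $nx=o(1)$, it follows that
\begin{equation}\label{r}
\int|r'|\,d\sigma\le n^2\delta,\qquad\int|fr'|\,d\sigma=o(\Delta).
\end{equation}
A decomposition of the same kind holds for $\alpha-p\rho^2$. This function has
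no component of degree $2$, so that $\|f_2\|\le o(\|f\|)+n^C\delta$.

By Chebyshev's inequality, $|g-f_0|\le4\|f-f_0\|+16\delta_2$ on a set of
$\nu$-measure greater than $1/2$. Since $0$ is a median of $g$, we get
$|f_0|\le4\|f-f_0\|+16\delta_2$. Thus $\|f\|\le C\|f^\sharp\|+n^C\delta$, and
(\ref{gap}) follows from (\ref{sharp}).

\vskip 0.2 truecm
\noindent STEP 4. Let $\eta$ be uniformly distributed on $G_{n,3}$. The mean
value of $\Omega$ is
\[
\int q\,d\sigma=\int N^kd\nu\ge1+k\int g\,d\nu
=1+k\int f\,d\nu+k\delta_2+o(\Delta).
\]
If $N_*>2$ at some point of $\sn\cap\eta$, then, by (\ref{grad}), $N_*>3/2$ on
a cap of radius $c$ about this point. This cap lies in $S_0$. Hence such $\eta$
have probability at most $C\sigma(S_0)$, and their contribution is negligible.

For the other $\eta$ we use (\ref{key}). If $y\perp u$, the mean value of
$|P_\eta y|^2$ over all $\eta\ni u$ is $2|y|^2/(n-1)$. So the mean value of
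$\Omega$ is at most
\[
1+k\int f\,d\sigma+C\|f\|^2+\frac Cn\,\|\nabla f\|^2+o(\Delta).
\]
Here $\|f\|^2=o(\Delta)$ by (\ref{gap}), and $\|\nabla f\|^2\le C\Delta$ by
(\ref{grad}), (\ref{off}) and (\ref{S2}). Comparing the two estimates, we get
\[
\delta_2\le\int f\,(1-p)\,d\sigma+o(\Delta)
=\int(f-f_0)(\alpha-p)\,d\sigma+o(\Delta).
\]
We substitute (\ref{lin}) and use (\ref{r}) and (\ref{gap}). The term
$f_0\int r'd\sigma$ is negligible. This gives
\[
\delta_2\le n\|f-f_0\|^2+o(\Delta)\le(5/8+o(1))\Delta,
\]
and therefore $\Delta\le3n^{-10}\delta$. On the other hand,
$H(g)\le4nf^2+4Q$ outside $S_0$, so that $\delta_1\le C\Delta$ by (\ref{gap}).
Thus $\delta\le Cn^{-10}\delta$, a contradiction.

We conclude that $\delta=0$, and the normalized body $K$ is the unit ball.
\hfill$\square$

\section{Appendix}

\noindent{\it Proof of Lemma \ref{tail}.} We set
\[
\psi_t(u)=\E\cos(t\sqrt n\,X\cdot u),\qquad T=(\log n)^2,\qquad
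V^\flat=\sum_{l<L}V_l,\qquad U=V-V^\flat.
\]
We have to estimate $(U,Mq)$. By (\ref{comp}), $\|V^\flat\|\le n^L$.

\vskip 0.2 truecm
\noindent STEP 1. Let $\mu$ be either $\sigma$ or $\nu$. We claim that
\begin{equation}\label{high}
\int_T^\infty t^2\,\|\psi_t\|_{L^2(\mu)}\,dt=\ninf.
\end{equation}
The sum of $2j$ independent copies of $X$ has an even log-concave density and
covariance matrix $2js^2I$. We express the value of this density at the origin
by Fourier inversion, bound it by (\ref{poin}), and pass to polar coordinates.
Since $\kappa_nn^{n/2}\ge1$ and $p\le(C\sqrt{\log n})^n$, we obtain
\[
\int_0^\infty t^{n-1}\int\psi_t^{2j}\,d\mu\,dt\le\big(\Lambda\sqrt{n/j}\,\big)^n,
\qquad\Lambda=C\log n.
\]
By H\"older's inequality, for every $r>0$ and every integer $j\ge1$,
\[
\int_r^{2r}\|\psi_t\|_{L^2(\mu)}\,\frac{dt}t
\le\Big(\frac{\Lambda\sqrt n}{r\sqrt j}\Big)^{n/(2j)}.
\]
Take $j=\lceil e^2\Lambda^2n/r^2\rceil$. If $r\le e\Lambda\sqrt n$, the
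right-hand side is at most $\exp(-r^2/(4e^2\Lambda^2))$. Otherwise it equals
$(\Lambda\sqrt n/r)^{n/2}$. Summation over $r=T,2T,4T,\dots$ gives
(\ref{high}).

For $Y\in\mathcal H_l$, $l$ even, we have
$(Y,\psi_t)=\E\,j_l(t\sqrt n\,|X|)Y(\Theta)$. Also
$\E(|X|^{-k}\mid\Theta)=\frac n{n-k}N^k(\Theta)$. Comparing the harmonic
components with the aid of (\ref{weber}), we see that
\[
Mq=\frac{n-k}n\,c_n\,n^{k/2}\int_0^\infty t^{k-1}\psi_t\,dt
\qquad\text{in }L^2(\sigma).
\]
The factor in front of the integral is bounded. Moreover,
\[
|(U,\psi_t)|\le C\|\psi_t\|_{L^2(\nu)}+n^L\|\psi_t\|.
\]
In view of (\ref{high}), it remains to prove that
\begin{equation}\label{low}
|(U,\psi_t)|\le Cn^{-L/5},\qquad0\le t\le T.
\end{equation}

\vskip 0.2 truecm
\noindent STEP 2. For such $t$, the variable $r=t\sqrt n\,|X|$ satisfies
$r\le S\sqrt n$, where $S=CT$. Let $J$ be the largest even integer not
exceeding $(\log n)^5$. Then
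\begin{equation}\label{Bl}
(S/\sqrt n)^lB_l\le n^{-l/5},\qquad0\le l\le J.
\end{equation}
By the Funk--Hecke formula, the kernel $(r\,\theta\cdot u)^j/j!$ annihilates
$\mathcal H_l$ unless $j=l+2i$ with an integer $i\ge0$. In that case its
multiplier is
\[
\frac{r^{l+2i}}{2^i\,i!\;n(n+2)\cdots(n+2l+2i-2)}\le b_{l,i},\qquad
b_{l,i}=\Big(\frac S{\sqrt n}\Big)^l\frac{(S^2/2)^i}{i!}.
\]
The sum of these multipliers over $i$, taken with the signs $(-1)^{l/2+i}$, is
$j_l(r)$. By (\ref{Bl}),
\[
\varepsilon:=\sum_{l\le J}\ \sum_{i:\ l+2i\ge J}b_{l,i}\,B_l
\le2^{-J}\sum_{l\ge0}(2n^{-1/5})^l\sum_{i\ge0}\frac{(2S^2)^i}{i!}=\ninf.
\]

In $(U,\psi_t)$, we replace the cosine by its Taylor polynomial of degree less
than $J$. The remainder is bounded by the non-negative kernel
$(S\sqrt n\,\Theta\cdot u)^J/J!$. We have $|U|\le p|\varphi|+|V^\flat|$. For
$l\le J$, the $l$-th component of the last function has norm at most
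$Cn^L\sqrt{B_l}$, while $\|p_l\|\le\sqrt{B_l}$. Hence the remainder contributes
at most $Cn^L\varepsilon$.

By Lemma \ref{moment}, $\E|V_l(\Theta)|\le CB_l$. So the Taylor polynomial
contributes
\[
\sum_{L\le l<J}\E\,j_l(r)\,V_l(\Theta)+O(\varepsilon).
\]
By the first bound in (\ref{bessel}) and by (\ref{Bl}), the absolute value of
this sum is at most $C\sum_{l\ge L}n^{-l/5}$. This proves (\ref{low}).
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{ANRY} M. A. Alfonseca, F. Nazarov, D. Ryabogin and V. Yaskin, A
solution to the fifth and the eighth Busemann--Petty problems in a small
neighborhood of the Euclidean ball. Adv. Math. 390 (2021), 107920.

\bibitem{BL} D. Bakry and M. Ledoux, L\'evy--Gromov's isoperimetric inequality
for an infinite dimensional diffusion generator. Invent. Math. 123 (1996),
259--281.

\bibitem{Ba} K. Ball, Logarithmically concave functions and sections of convex
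sets in $\rn$. Studia Math. 88 (1988), 69--84.

\bibitem{BGL} S. G. Bobkov, I. Gentil and M. Ledoux, Hypercontractivity of
Hamilton--Jacobi equations. J. Math. Pures Appl. 80 (2001), 669--696.

\bibitem{BZ} J. Bourgain and G. Zhang, On a generalization of the
Busemann--Petty problem. In: Convex Geometric Analysis, MSRI Publ. 34,
Cambridge Univ. Press, 1999, 65--76.

\bibitem{BI} D. C. Brydges and J. Z. Imbrie, Branched polymers and dimensional
reduction. Ann. of Math. 158 (2003), 1019--1039.

\bibitem{BP} H. Busemann and C. M. Petty, Problems on convex bodies. Math.
Scand. 4 (1956), 88--94.

\bibitem{CFP} T. A. Courtade, M. Fathi and A. Pananjady, Existence of Stein
kernels under a spectral gap, and discrepancy bounds. Ann. Inst. H. Poincar\'e
Probab. Statist. 55 (2019), 777--790.

\bibitem{D} J. Duoandikoetxea, Reverse H\"older inequalities for spherical
harmonics. Proc. Amer. Math. Soc. 101 (1987), 487--491.

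\bibitem{F} M. Fathi, Higher-order Stein kernels for Gaussian approximation.
Studia Math. 256 (2021), 241--258.

\bibitem{Kl} B. Klartag, Logarithmic bounds for isoperimetry and slices of
convex sets. Ars Inveniendi Analytica (2023), Paper No. 4.

\bibitem{KR} B. Klartag and O. Regev, Quantum one-way communication can be
exponentially stronger than classical communication. Proc. 43rd ACM Symposium
on Theory of Computing, 2011, 31--40.

\bibitem{Ko} A. Koldobsky, A functional analytic approach to intersection
bodies. Geom. Funct. Anal. 10 (2000), 1507--1526.

\bibitem{LLX} C. Lin, Y.-D. Liu and G. Xiong, An affirmative solution to the
generalized Busemann--Petty problem with subspace dimensions $2$ and $3$.
Preprint, arXiv:2608.05621.

\bibitem{Lu} E. Lutwak, A minimax inequality for inscribed cones. J. Math.
Anal. Appl. 176 (1993), 148--155.

\bibitem{Mu} Z. Mustafaev, A minimax inequality for inscribed cones revisited.
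Canad. Math. Bull., published online 2023.

\bibitem{RS} C. A. Rogers and G. C. Shephard, Convex bodies associated with a
given convex body. J. London Math. Soc. 33 (1958), 270--281.

\bibitem{Ro} T. Royen, A simple proof of the Gaussian correlation conjecture
extended to some multivariate gamma distributions. Far East J. Theor. Stat. 48
(2014), 139--145.

\bibitem{Ru} B. Rubin, Intersection bodies and generalized cosine transforms.
Adv. Math. 218 (2008), 696--727.

\bibitem{Sch} R. Schneider, Convex Bodies: The Brunn--Minkowski Theory. 2nd
ed., Cambridge Univ. Press, 2014.

\bibitem{Sh} S. Shao, Central sections, polarity, and the fifth problem of
Busemann and Petty. Preprint, arXiv:2612.41854.

\bibitem{W} G. N. Watson, A Treatise on the Theory of Bessel Functions. 2nd
ed., Cambridge Univ. Press, 1944.

\end{thebibliography}

\end{document}
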